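\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[bookmarks=false]{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\Err}{Err}

\newcommand{\iso}{\cong}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\U}{\mathrm U}
\newcommand{\co}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
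\newcommand{\bE}{\mathbf E}
\newcommand{\Eb}{\overline{\mathcal E}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{subsection}

\begin{document}

\title[Proper special cycles and intersection formulas]{Proper special cycles and intersection formulas on moduli spaces of unitary shtukas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine exactly which special cycles on moduli spaces of unitary shtukas are proper. The answer includes a new family in corank two, containing cycles of middle codimension for $\U(4)$. We then prove a Gross-Zagier style formula for every proper special cycle of positive virtual dimension, in every rank. This settles two conjectures of Chen and Howard, one of them after correction by a character.
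\end{abstract}

\maketitle


\section{Introduction}


Chen and Howard \cite{CH} conjectured that every proper special cycle of middle codimension on a moduli space of unitary shtukas satisfies a Gross-Zagier style formula: its intersection with an arithmetic theta lift should be given by a higher central derivative of a base-change $L$-function. They proved such a formula for certain cycles in rank two, and Feng-Howard-Mkrtchyan \cite{FHM} extended it to all nonsingular cycles in rank two. In higher rank, no proper special cycle of middle codimension was known.

In this paper we find all the proper special cycles, in every rank and codimension, and compute their intersections with arithmetic theta lifts. In rank four this gives the first formulas of the kind predicted in \cite{CH}.


\subsection{Proper special cycles}


Let $k$ be a finite field with an odd number $q$ of elements. Let $\nu\colon X'\to X$ be an \'etale double cover of smooth, projective, geometrically connected curves over $k$, with involution $\sigma$ and function fields $F'/F$. Fix $n\ge1$ and an even integer $r\ge0$, and let $\Sht^r_{\U(n)}\to (X')^r$ be the moduli stack of unitary shtukas of \cite{FYZ1}. It is smooth of dimension $rn$.

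A \emph{hermitian pair} $(\cE,a)$ of rank $m$ consists of a rank $m$ vector bundle $\cE$ on $X'$ and a hermitian morphism $a\colon\cE\to\sigma^*\cE^\vee$. For $m\le n$, Feng-Yun-Zhang \cite{FYZ1,FYZ2} attach to it a finite morphism $\cZ^r_\cE(a)\to\Sht^r_{\U(n)}$ and a class
\[
[\cZ^r_\cE(a)]\in\Ch_{r(n-m)}(\cZ^r_\cE(a)).
\]
If $\cZ^r_\cE(a)$ is proper over $k$, this class defines an element of the Chow group with proper support $\Ch_c^{rm}(\Sht^r_{\U(n)})$. It then has an intersection number with every class of complementary codimension.

The morphism $a$ induces an injective hermitian morphism $\bar a$ on $\Eb=\cE/\ker(a)$. Set $\rank(a)=\rank(\Eb)$. The divisor of $\det(\bar a)$ is the pullback of an effective divisor $D(a)$ on $X$, and we define
\[
\Diff(a)=\{\text{places of $F$ that are inert in $F'$ and have odd multiplicity in $D(a)$}\}.
\]
This set depends only on the generic fiber of $(\Eb,\bar a)$.

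\begin{theorem}\label{thm:proper}
The stack $\cZ^r_\cE(a)$ is proper over $k$ if and only if either
\begin{enumerate}
\item $\rank(a)\ge n-1$, or
\item $\rank(a)=n-2$ and $\#\Diff(a)>r$.
\end{enumerate}
In all other cases it is not even quasi-compact.
\end{theorem}

The proof occupies \S\S\ref{ss:unbounded} and \ref{ss:proper}. Properness in case (1) is \cite[Proposition 7.13]{FYZ1} together with \cite[Theorems 1.1.1 and 1.1.4]{FHM}. No properness was known beyond that case; see \cite[Remark 1.1.2]{FHM}. Case (2) occurs for every $n\ge3$ and every $r$, and gives proper cycles of virtual dimension $2r$ that surject onto $(X')^r$ (Example \ref{ex:exist}).

In middle codimension, $n=2m$, the list is as follows. For $m=1$ the cycle is proper exactly when $a\neq0$. For $m=2$ it is proper exactly when $a$ is injective and $\#\Diff(a)>r$. For $m\ge3$ it is never proper. The problem of finding proper cycles for $m=2$, and proving an intersection formula for them, was posed in \cite[\S1.3]{CH}.

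The inequality in (2) is the counterpart of Lau's properness criterion \cite{Lau} for shtukas over a quaternion algebra. That criterion was extended to legs at ramified places by Choi-Kim-Park \cite{CKP}. We do not use these results, but our proof follows the method of Drinfeld \cite{Dri} and Lau for analyzing degenerations.


\subsection{The arithmetic Siegel-Weil formula}


Let $H_m$ be the quasi-split unitary group in $2m$ variables over $F$, and let $\eta$ be the quadratic character of $F'/F$. Throughout the paper $\chi$ is an unramified Hecke character of $F'$ whose restriction to $\A_F^\times$ is $\eta^n$. Let $\widetilde E(g,s,\chi)$ be the renormalized spherical Siegel Eisenstein series on $H_n$, and $\widetilde E_{(\cE,a)}(s,\chi)$ its geometric Fourier coefficients; see \S\ref{ss:eisenstein}. Abbreviate
\[
d(\cE)=\rank(\cE)\deg(\omega_X)-\deg(\cE),\qquad
\partial^r=\frac1{(\log q)^r}\,\frac{d^r}{ds^r}\Big|_{s=0}.
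\]
The link between Theorem \ref{thm:proper} and $L$-functions is the following statement, which is \cite[Conjecture 3.1.2]{CH}.

\begin{theorem}\label{thm:ASW}
If $(\cE,a)$ has rank $n$ and $\cZ^r_\cE(a)$ is proper, then
\[
\deg\,[\cZ^r_\cE(a)]=\frac{q^{\frac n2d(\cE)}}{\chi(\det\cE)}\,\partial^r\widetilde E_{(\cE,a)}(s,\chi).
\]
\end{theorem}

For injective $a$ this is the main theorem of \cite{FYZ1}, and for $\rank(a)=n-1$ it is the main theorem of \cite{FHM}. In \S\ref{ss:ASW} we deduce all the singular cases from the injective one, by showing that both sides satisfy one recursion and comparing rates of growth. There are related ideas over number fields. R.~Chen \cite{Che} obtains corank one terms as limits of nonsingular terms, and Yuan-Zhang \cite{YZ} use automorphy to determine degenerate terms from the others.


\subsection{Intersections with arithmetic theta lifts}
\label{ss:lifts}


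Feng-Yun-Zhang have now proved their modularity conjecture \cite{FYZ3}. It says that for $m\le n$ the classes
\[
Z^{r,\chi}_{(\cE,a)}=\chi(\det\cE)\,q^{-\frac n2d(\cE)}\,[\cZ^r_\cE(a)]\in\Ch^{rm}(\Sht^r_{\U(n)})_\C
\]
are the geometric Fourier coefficients of a function $Z^{r,\chi}$ on $[H_m]/K_m$. Here $[H_m]=H_m(F)\backslash H_m(\A_F)$, and $K_m$ is the standard maximal compact subgroup. Let $f$ be a nonzero $K_m$-fixed vector in an irreducible cuspidal automorphic representation $\pi$ of $H_m$. Its \emph{arithmetic theta lift} is
\[
\vartheta^{r,\chi}(f)=\int_{[H_m]}f(h)Z^{r,\chi}(h)\,dh .
\]

\begin{theorem}\label{thm:GKZ}
Suppose $n=2m$. For every hermitian pair $(\cE_2,a_2)$ of rank $m$ such that $\cZ^r_{\cE_2}(a_2)$ is proper,
\begin{multline*}
\deg\big(\vartheta^{r,\chi}(f)\cdot[\cZ^r_{\cE_2}(a_2)]\big)\\
=\chi(\det\cE_2)\,f_{(\cE_2,-a_2)}\,q^{md(\cE_2)}\,
\partial^r\Big(q^{ns\deg(\omega_X)}L\big(s+\tfrac12,\mathrm{BC}(\pi)\otimes\chi\big)\Big).
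\end{multline*}
In particular, this holds on $\Sht^r_{\U(4)}$ whenever $a_2$ is injective and $\#\Diff(a_2)>r$.
\end{theorem}

Apart from the factor $\chi(\det\cE_2)$, this is \cite[Conjecture 1.3.1]{CH}, and for $n=2$ it is \cite[Theorem 1.3.3]{CH} and \cite[Corollary 1.2.1]{FHM}. That factor is missing from the arXiv versions of those statements; see Remark \ref{rem:factor}.

Theorem \ref{thm:GKZ} is a special case of a formula that holds in every rank. Write $n=m_1+m_2$ with $m_1,m_2\ge1$, take $f$ on $H_{m_1}$, and set $l=m_2-m_1$. If $l\ge0$, then $f$ and $\chi$ determine a Klingen Eisenstein series $E^{\mathrm{Kl}}(g,s,f)$ on $H_{m_2}$, defined in \S\ref{ss:duplication}. We renormalize it by
\begin{equation}\label{klingen}
\widetilde E^{\mathrm{Kl}}(g,s,f)=q^{ns\deg(\omega_X)}
L\big(s+\tfrac{l+1}2,\mathrm{BC}(\pi)\otimes\chi\big)
\prod_{i=1}^{l}L(2s+i,\eta^i)\cdot E^{\mathrm{Kl}}(g,s,f).
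\end{equation}
If $l<0$, set $\widetilde E^{\mathrm{Kl}}=0$.

\begin{theorem}\label{thm:all ranks}
For every hermitian pair $(\cE_2,a_2)$ of rank $m_2$ such that $\cZ^r_{\cE_2}(a_2)$ is proper,
\begin{equation}\label{main}
\deg\big(\vartheta^{r,\chi}(f)\cdot[\cZ^r_{\cE_2}(a_2)]\big)
=\frac{q^{\frac n2d(\cE_2)}}{\chi(\det\cE_2)}\,\partial^r\widetilde E^{\mathrm{Kl}}_{(\cE_2,a_2)}(s,f).
\end{equation}
\end{theorem}

There are often enough proper special cycles to represent the theta lift itself. In that case the hypothesis on $(\cE_2,a_2)$ can be dropped.

\begin{theorem}\label{thm:no properness}
Suppose $f_{(\cE_0,a_0)}\ne0$ for at least one pair with $a_0$ injective and $\cZ^r_{\cE_0}(a_0)$ proper. Then $\vartheta^{r,\chi}(f)$ lifts to a finite linear combination of proper special cycles in $\Ch_c^{rm_1}(\Sht^r_{\U(n)})_\C$, for which \eqref{main} holds for \emph{every} hermitian pair $(\cE_2,a_2)$ of rank $m_2$.

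The hypothesis on $f$ always holds if $n=2$. It also holds if $m_1\ge n-2$ and $\pi_v$ is an irreducible principal series at more than $r$ inert places $v$.
\end{theorem}

These three theorems are proved in \S\ref{ss:main}. By Theorem \ref{thm:proper}, the $L$-functions they reach are those of cusp forms on $H_1$ and $H_2$. We do not prove a formula in middle codimension for $m\ge3$, where the conjecture of \cite{CH} turns out to have no cases.

\begin{remark}
We use \cite{FYZ3} only to make $\vartheta^{r,\chi}(f)$ canonical, and to identify it with the image of the class in Theorem \ref{thm:no properness}. One can instead define $\vartheta^{r,\chi}(f)$ by evaluating the Fourier series $Z^{r,\chi}$ at arbitrary representatives of the finitely many double cosets supporting $f$. The proofs of Theorems \ref{thm:GKZ} and \ref{thm:all ranks} apply to every such choice.
\end{remark}


\subsection{Notation}


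We write $\cE^*$ for the linear dual of a vector bundle on $X'$, and $\cE^\vee=\cE^*\otimes\omega_{X'}$ for its Serre dual. A morphism $a\colon\cE\to\sigma^*\cE^\vee$ is \emph{hermitian} if $\sigma^*a^\vee=a$. The pair $(\cE,a)$ is \emph{self-dual} if $a$ is an isomorphism. Subbundles are saturated. For a $k$-scheme $S$, pullback along $\mathrm{id}\times\mathrm{Frob}_S$ on $X'_S$ is denoted by $\tau$. Chow groups have rational coefficients.

We allow pairs of rank $0$, with $H_0$ trivial and $\cZ^r_0(0)=\Sht^r_{\U(n)}$. Results in \cite{FYZ1,FYZ2} are numbered as they are cited in \cite{CH}.


\section{Automorphic forms on unitary groups}


After fixing notation we prove three automorphic results. Proposition \ref{prop:duplication} extends the duplication formula of \cite{CH} to groups of unequal rank. Proposition \ref{prop:degenerate} describes how a singular Fourier coefficient depends on the kernel of its index, and is needed for Theorem \ref{thm:ASW}. Proposition \ref{prop:poincare} is needed only for Theorem \ref{thm:no properness}.


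\subsection{Siegel Eisenstein series}
\label{ss:eisenstein}


Our conventions are those of \cite[\S2]{CH}. The group $H_m$ is the isometry group of the skew-hermitian form on $(F')^{2m}$ with matrix $w_m$, where
\[
w_m=\begin{pmatrix}&I_m\\-I_m&\end{pmatrix},\qquad
m(\alpha)=\begin{pmatrix}\alpha&\\&\sigma({}^t\alpha^{-1})\end{pmatrix},\qquad
n(b)=\begin{pmatrix}I_m&b\\&I_m\end{pmatrix}.
\]
The elements $m(\alpha)$ and $n(b)$, with $\alpha\in\mathrm{Res}_{F'/F}\GL_m$ and $b\in\Herm_m$, generate the Siegel parabolic $P_m$. It is the stabilizer of the \emph{standard Lagrangian}, spanned by the first $m$ basis vectors. Both $K_m$ and $[\Herm_m]$ have volume $1$. Orthogonal direct sum defines an embedding
\[
i_0\colon H_{m_1}\times H_{m_2}\to H_{m_1+m_2}
\]
with $i_0(m(\alpha_1),m(\alpha_2))=m(\mathrm{diag}(\alpha_1,\alpha_2))$, and likewise for $n(b)$.

Fix a nontrivial character $\psi_0$ of $k$. For a hermitian matrix $T$ with entries in the rational differentials of $X'$, put $\psi_T(b)=\psi_0(\mathrm{Res}(-\mathrm{Tr}\,Tb))$. A smooth function $\phi$ on $[H_m]$ is the sum of its Fourier coefficients
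\[
\phi_T(g)=\int_{[\Herm_m]}\phi(n(b)g)\,\psi_T(b)\,db .
\]
An element $\alpha\in\GL_m(\A_{F'})$ determines a vector bundle $\cE$ with generic fiber $(F')^m$ and $q^{\deg\cE}=|\det\alpha|_{F'}$. In this way $\chi$ becomes a character of $\Pic(X')$. If $\phi$ is $K_m$-fixed, then $\phi_T(m(\alpha))$ vanishes unless $T$ defines a morphism $a\colon\cE\to\sigma^*\cE^\vee$. When it does, $\phi_{(\cE,a)}=\phi_T(m(\alpha))$ is the \emph{geometric Fourier coefficient}. As $\chi$ is trivial on norms,
\begin{equation}\label{conjugate dual}
\chi(\sigma(x))=\chi(x)^{-1}.
\end{equation}

Let $\Phi^{(m)}_s$ be the right $K_m$-invariant function on $H_m(\A_F)$ whose value at $n(b)m(\alpha)$ is $\chi(\det\alpha)|\det\alpha|_{F'}^{s+m/2}$. For $\alpha\in\GL_j(\A_{F'})$ and $h\in H_{n-j}(\A_F)$ we have
\begin{equation}\label{restriction}
\Phi^{(n)}_s\big(i_0(m(\alpha),h)\big)=\chi(\det\alpha)\,|\det\alpha|_{F'}^{s+n/2}\,\Phi^{(n-j)}_{s+j/2}(h).
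\end{equation}
The renormalized Eisenstein series is
\[
\widetilde E(g,s,\chi)=q^{ns\deg(\omega_X)}\prod_{i=1}^nL(2s+i,\eta^i)\sum_{\gamma\in P_n(F)\backslash H_n(F)}\Phi_s^{(n)}(\gamma g).
\]
It converges absolutely for $\mathrm{Re}(s)>n/2$, continues meromorphically, and is holomorphic at $s=0$. We identify the coset of $\gamma$ with the image of the standard Lagrangian under $\gamma^{-1}$.

Suppose $n=m_1+m_2$, and fix a pair $(\cE_2,a_2)$ of rank $m_2$. Denote by $\widetilde D(g_1,s)$ the $(\cE_2,a_2)$-coefficient of $g_2\mapsto\widetilde E(i_0(g_1,g_2),s,\chi)$. It is a function on $[H_{m_1}]/K_{m_1}$, with coefficients
\begin{equation}\label{kernel coefficients}
\widetilde D_{(\cE_1,a_1)}(s)=\sum_{a=\left(\begin{smallmatrix}a_1&*\\ *&a_2\end{smallmatrix}\right)}\widetilde E_{(\cE_1\oplus\cE_2,a)}(s,\chi).
\end{equation}


\subsection{The duplication formula in unequal ranks}
\label{ss:duplication}


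Let $f\in\pi$ be a $K_{m_1}$-fixed cusp form as in \S\ref{ss:lifts}. Recall that cusp forms have compact support on $[H_{m_1}]$. Define
\[
f^\chi(h)=\chi(\det h)\,f(h^\dagger),
\]
where $\dagger$ is conjugation by $\mathrm{diag}(I_{m_1},-I_{m_1})$.

Suppose $l=m_2-m_1\ge0$. Let $Q\subset H_{m_2}$ be the stabilizer of the span of the first $l$ basis vectors, and $N_Q$ its unipotent radical. Let $\Psi_s$ be the function on $N_Q(\A_F)\backslash H_{m_2}(\A_F)/K_{m_2}$ with
\[
\Psi_s\big(i_0(m(\alpha),h)\big)=\chi(\det\alpha)\,|\det\alpha|_{F'}^{s+n/2}f^\chi(h)
\]
for $\alpha\in\GL_l(\A_{F'})$ and $h\in H_{m_1}(\A_F)$. The Klingen Eisenstein series is
\[
E^{\mathrm{Kl}}(g,s,f)=\sum_{\gamma\in Q(F)\backslash H_{m_2}(F)}\Psi_s(\gamma g).
\]
The next result is the function field form of the pullback formula of Garrett \cite{Gar} and Shimura \cite{Shi}.

\begin{proposition}\label{prop:duplication}
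For all $m_1,m_2\ge 1$ with $m_1+m_2=n$,
\[
\int_{[H_{m_1}]}\widetilde E(i_0(g_1,g_2),s,\chi)\,f(g_1)\,dg_1=\widetilde E^{\mathrm{Kl}}(g_2,s,f).
\]
\end{proposition}

\begin{proof}
We may assume $\mathrm{Re}(s)\gg0$. Let $\delta\in H_{2m_1}(F)$ carry the Lagrangian $\{(x,x,y,-y)\}$ to the standard one. By \cite[Theorem 2.4.2 and Proposition 2.4.6]{CH},
\begin{equation}\label{equal rank}
\int_{H_{m_1}(\A_F)}\Phi_s^{(2m_1)}(\delta\,i_0(g_1,h))f(g_1)\,dg_1
=\frac{L(s+\frac12,\mathrm{BC}(\pi)\otimes\chi)}{\prod_{i=1}^{2m_1}L(2s+i,\eta^{i+n})}\,f^\chi(h).
\end{equation}
This is stated there for $\chi$ trivial on $\A_F^\times$, but that assumption plays no role. Indeed, the substitution $g_1\mapsto h^\dagger g_1$ turns the integral into $\chi(\det h)$ times the value at $h^\dagger$ of a $K_{m_1}$-fixed vector of $\pi$. That vector is $f$ multiplied by the unramified doubling zeta integral, which is computed for every unramified $\chi$ in \cite{Li}, following \cite{PSR}.

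Write $(F')^{2n}=V_1\oplus V_2$ for the decomposition defining $i_0$. Giving a Lagrangian $L$ is equivalent to giving the totally isotropic subspaces $Y_i=L\cap V_i$ and an anti-isometry $Y_1^\perp/Y_1\iso Y_2^\perp/Y_2$. Unfold the integral along the $H_{m_1}(F)$-orbits of Lagrangians.

If $Y_1\ne0$, the stabilizer of $L$ in $H_{m_1}$ contains the unipotent radical of the stabilizer of $Y_1$ as a normal subgroup. Such an orbit contributes $0$, as $f$ is cuspidal. If $Y_1=0$ then $\dim Y_2=l$, so the proposition is proved when $l<0$.

Let $l\ge0$. For each $Y_2$ of dimension $l$, the Lagrangians with $Y_1=0$ form one free orbit. Omitting the normalizing factor of $\widetilde E$, the integral is therefore
\[
\sum_{\gamma\in Q(F)\backslash H_{m_2}(F)}I(\gamma g_2),\qquad
I(g_2)=\int_{H_{m_1}(\A_F)}\Phi^{(n)}_s\big(i_0(1,\delta)\,m(p)\,i_0(g_1,g_2)\big)f(g_1)\,dg_1 .
\]
Here $p$ is the permutation matrix for which conjugation by $m(p)$ sends $i_0(g_1,i_0(g_0,h))$ to $i_0(g_0,i_0(g_1,h))$, with $g_0\in H_l$.

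The function $I$ is right $K_{m_2}$-invariant. It is left $N_Q(\A_F)$-invariant, because $i_0(1,N_Q)$ commutes with $i_0(H_{m_1},1)$ and acts unipotently on every Lagrangian containing the subspace that defines $Q$. By \eqref{restriction}, and \eqref{equal rank} at $s+l/2$,
\[
I=\frac{L(s+\frac{l+1}2,\mathrm{BC}(\pi)\otimes\chi)}{\prod_{i=l+1}^{n}L(2s+i,\eta^{i})}\,\Psi_s ,
\]
where we have used $n=l+2m_1$. Restoring the normalizing factor gives \eqref{klingen}.
\end{proof}

\begin{remark}\label{rem:factor}
If $l=0$ then $E^{\mathrm{Kl}}=f^\chi$. We have $\chi(\det m(\alpha))=\chi(\det\alpha)^2$ by \eqref{conjugate dual}, while $m(\alpha)^\dagger=m(\alpha)$ and $n(b)^\dagger=n(-b)$. Hence
\begin{equation}\label{square}
(f^\chi)_{(\cE_2,a_2)}=\chi(\det\cE_2)^2\,f_{(\cE_2,-a_2)} .
\end{equation}
The exponent $2$ is lost in the passage to geometric coefficients in \cite[\S2.4]{CH}. This accounts for the extra factor in Theorem \ref{thm:GKZ}.

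As a check, let $\xi$ be an unramified character of $[\U(1)]$. Replace $\chi(x)$ by $\chi(x)\xi(x/\sigma(x))$, and $f$ by $f\cdot(\xi^{-1}\circ\det)$. The theta lift and the $L$-function do not change. Neither does the product $\chi(\det\cE_2)f_{(\cE_2,-a_2)}$, although its two factors may.
\end{remark}


\subsection{Degenerate coefficients}


For a pair $(\cE,a)$ of rank $n$, abbreviate
\[
\bE(\cE,a;s)=\frac{q^{\frac n2d(\cE)}}{\chi(\det\cE)}\,\widetilde E_{(\cE,a)}(s,\chi).
\]
We need only a coarse form of the usual expansion of singular coefficients, for which see \cite[\S5.2]{GS}.

\begin{proposition}\label{prop:degenerate}
Let $\cK=\ker(a)$ have rank $c$. Then
\[
\bE(\cE,a;s)=\sum_{j=0}^c\bE_j(\cK,\Eb,\bar a;s)
\]
for meromorphic functions $\bE_j$ that depend only on the isomorphism classes of $\cK$ and $(\Eb,\bar a)$. For every line bundle $\cL$ on $X'$ they satisfy
\begin{equation}\label{homogeneity}
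\bE_j(\cK\otimes\cL,\Eb,\bar a;s)=q^{((2j-c)s-j(c-j))\deg\cL}\,\bE_j(\cK,\Eb,\bar a;s).
\end{equation}
\end{proposition}

\begin{proof}
Take $\mathrm{Re}(s)\gg0$, and let $(\alpha,T)$ represent $(\cE,a)$. Group the terms of the Eisenstein series according to the intersection $U\subset(F')^n$ of the corresponding Lagrangian with the standard one. To compute the contribution of a given $U$, of dimension $j$, we may change basis so that $U$ is spanned by the first $j$ basis vectors. The terms in question are then indexed by
\[
i_0\big(1,w_{n-j}^{-1}n(b)\big),\qquad b\in\Herm_{n-j}(F).
\]
Each is invariant under left translation of $g$ by $n(b')$, for any adelic $b'$ whose lower right block of size $n-j$ vanishes. So these terms contribute to the $T$-coefficient only if $T=\mathrm{diag}(0_j,T')$, that is, only if $U$ is the generic fiber of a subbundle $\cK'\subset\cK$. In that case they contribute
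\[
\int_{\Herm_{n-j}(\A_F)}\Phi^{(n)}_s\big(i_0(1,w_{n-j}^{-1}n(b))\,m(\alpha)\big)\,\psi_{T'}(b)\,db .
\]

By the Iwasawa decomposition we may assume $\alpha=u\cdot\mathrm{diag}(\alpha_1,\alpha_2)$. Here $u$ is block upper triangular and unipotent, and $\alpha_1$, $\alpha_2$ represent $\cK'$, $\cE/\cK'$. The element $m(u)$ lies in the unipotent radical of the stabilizer of $U$ in $H_n$. This radical is contained in $P_n$ and normalized by $i_0(1,H_{n-j})$, so $u$ may be dropped. Applying \eqref{restriction} and substituting $b\mapsto\alpha_2b\,\sigma({}^t\alpha_2)$, we obtain
\[
\chi(\det\cE)\,q^{(s+\frac n2)\deg\cK'+(\frac n2-j-s)\deg(\cE/\cK')}
\int_{\Herm_{n-j}(\A_F)}\Phi^{(n-j)}_{s+j/2}\big(w_{n-j}^{-1}n(b)\big)\psi_{T''}(b)\,db
\]
with $T''=\sigma({}^t\alpha_2)T'\alpha_2$. The last integral depends only on the local isometry classes of the hermitian bundle $\cE/\cK'$. Locally this bundle is the sum of $(\Eb,\bar a)$ and a zero form of rank $c-j$. Thus the subspaces of dimension $j$ contribute to $\bE(\cE,a;s)$ a term
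\[
\bE_j=C_j(\Eb,\bar a;s)\sum_{\cK'\subset\cK,\ \rank\cK'=j}q^{(2s+j)\deg\cK'-(s+j)\deg\cK},
\]
with $C_j$ independent of $\cK$. This satisfies \eqref{homogeneity}.

Finally, fix $\cL$ of nonzero degree and apply the expansion to the pairs $((\cK\otimes\cL^t)\oplus\Eb,0\oplus\bar a)$ for $0\le t\le c$. The $c+1$ multipliers in \eqref{homogeneity} are distinct functions of $s$. Inverting a Vandermonde matrix therefore gives the meromorphic continuation of each $\bE_j$.
\end{proof}

\begin{lemma}\label{lem:analytic recursion}
Let $(\cE_2,a_2)$ have rank $n-c$. Let $\cK$ be a vector bundle of rank $c$ with no nonzero morphism to $\sigma^*\cK^\vee$ or to $\sigma^*\cE_2^\vee$. Then
\[
\sum_{a=\left(\begin{smallmatrix}*&*\\ *&a_2\end{smallmatrix}\right)}\bE(\sigma^*\cK^*\oplus\cE_2,a;s)=q^{n\deg\cK}\,\bE(\cK\oplus\cE_2,0\oplus a_2;s).
\]
\end{lemma}

\begin{proof}
If $\alpha$ represents $\cK$, then $\sigma({}^t\alpha^{-1})$ represents $\sigma^*\cK^*$. The elements $m(\alpha)$ and $m(\sigma({}^t\alpha^{-1}))$ are conjugate by $w_c\in H_c(F)\cap K_c$, so $\widetilde D$ takes the same value at both. Expand the two values using \eqref{kernel coefficients}. By hypothesis, the expansion at $m(\alpha)$ has the single term $0\oplus a_2$. It remains to note that $\chi(\det\sigma^*\cK^*)=\chi(\det\cK)$ and $d(\sigma^*\cK^*)=d(\cK)+2\deg\cK$.
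\end{proof}


\subsection{Coefficients of a prescribed local type}


Fix $m\ge1$ and a nonempty finite set $S$ of places of $F$. For each $v\in S$ fix an isometry class $\Omega_v$ of nonsingular hermitian matrices of differentials at $v$, of size $m$. The set $\Omega=\prod_{v\in S}\Omega_v$ is open. It is stable under $T\mapsto-T$, because $-1$ is a local norm at every place. A hermitian pair \emph{has type $\Omega$} if its matrix $T$ lies in $\Omega$.

\begin{proposition}\label{prop:poincare}
Let $f$ be a nonzero $K_m$-fixed vector in an irreducible cuspidal representation $\pi$ of $H_m$.
\begin{enumerate}
\item Suppose $f$ has a nonzero geometric Fourier coefficient of type $\Omega$. There are finitely many pairs $(\cE^{(j)},a^{(j)})$ of type $\Omega$, and constants $c_j$, such that every function $\phi$ on $[H_m]/K_m$ satisfies
\[
\int_{[H_m]}f\phi=\sum_jc_j\,\phi_{(\cE^{(j)},a^{(j)})} .
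\]
\item The hypothesis of (1) holds if $\pi_v$ is an irreducible principal series for all $v\in S$.
\end{enumerate}
\end{proposition}

\begin{proof}
The first step is an argument of Howe \cite{How}. Let $\mathscr V$ be the space of smooth functions $\phi$ on $[H_m]$ such that $\phi_T$ vanishes identically for every rational $T\in\Omega$. It is stable under right translation. Let $\mathscr J$ be the space of $\xi\in C_c^\infty(\Herm_m(F_S))$ whose Fourier transform $\hat\xi$ is supported in $\Omega$. It acts on functions by
\[
(\xi\phi)(g)=\int\xi(b)\phi(gn(b))\,db .
\]
If $g$ has trivial components at $S$, then
\begin{equation}\label{howe}
(\xi\phi)_T(g)=\hat\xi(T)\,\phi_T(g).
\end{equation}
Such $g$ are dense in $[H_m]$ by weak approximation, so $\mathscr J$ kills $\mathscr V$. Conversely, \eqref{howe} at $g=1$ shows that a translation-stable space killed by $\mathscr J$ lies in $\mathscr V$. By the Iwasawa decomposition, a $K_m$-fixed function lies in $\mathscr V$ if and only if its geometric coefficients of type $\Omega$ all vanish.

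We claim that, under the hypothesis of (1), $\int f\phi=0$ for all $\phi\in\mathscr V$. Otherwise the invariant pairing $\pi\times\mathscr V\to\C$ has trivial left kernel, by the irreducibility of $\pi$. The adjoint of $\xi\in\mathscr J$ is $b\mapsto\xi(-b)$, which again lies in $\mathscr J$. So $\mathscr J$ kills $\pi$, whence $f\in\mathscr V$, a contradiction.

Let $\mathscr C$ be the space of finitely supported functions on $[H_m]/K_m$. Its algebraic dual is the space of all functions on that set. Each functional $\phi\mapsto\phi_{(\cE,a)}$ involves finitely many values of $\phi$, so it is integration against an element $P_{(\cE,a)}\in\mathscr C$. By the claim, every linear form on $\mathscr C$ that kills the $P_{(\cE,a)}$ of type $\Omega$ also kills $f$. Thus $f$ lies in their span, which proves (1).

Under the hypothesis of (2), the representation $\bigotimes_{v\in S}\pi_v$ is induced from $P_m(F_S)$. Functions supported on the open Bruhat cell provide a copy of the regular representation $C_c^\infty(\Herm_m(F_S))$ inside it, and no nonzero $\xi$ kills this. Hence $\pi\not\subset\mathscr V$, and so $f\notin\mathscr V$.
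\end{proof}


\section{Cycles on moduli spaces of shtukas}


We begin by recalling what we need from \cite{FYZ1,FYZ2}. In \S\ref{ss:unbounded} we show that the cycles not listed in Theorem \ref{thm:proper} are unbounded, and in \S\ref{ss:proper} that those of case (2) are proper. In \S\ref{ss:poisson} we prove the geometric counterpart of Lemma \ref{lem:analytic recursion}. The last two subsections deduce the intersection formulas.


\subsection{The cycle classes}
\label{ss:classes}


An $S$-point of $\Sht^r_{\U(n)}$ consists of legs $x_1,\dots,x_r\in X'(S)$, self-dual hermitian bundles $\cF_0,\dots,\cF_r$ of rank $n$ on $X'_S$, an isometry $\cF_r\iso{}^\tau\cF_0$, and inclusions of vector bundles
\[
\cF_{i-1}\supset\cF_i^\flat\subset\cF_i
\]
compatible with the hermitian forms. The quotient $\cF_i/\cF_i^\flat$ is a line bundle on the graph of $\sigma x_i$, and defines the tautological bundle $\ell_i$. The quotient $\cF_{i-1}/\cF_i^\flat$ is a line bundle on the graph of $x_i$. The residue of the hermitian form identifies it with $\ell_i^{-1}$.

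A point of $\cZ^r_\cE(a)$ consists of such a shtuka and morphisms $\cE_S\to\cF_i$ that respect the hermitian forms, the modifications, and the isometry $\cF_r\iso{}^\tau\cF_0$. This is a separated Deligne-Mumford stack, locally of finite type over $k$ \cite[\S\S6--7]{FYZ1}.

For a vector bundle $\cK$ on $X'$, put
\[
\eu(\cK)=\prod_{i=1}^rc_{\mathrm{top}}\big(x_i^*\sigma^*\cK^*\otimes\ell_i\big)\in\Ch^{r\rank\cK}(\Sht^r_{\U(n)}).
\]
We use the following three facts.

\begin{enumerate}
\item[(Z1)] The locus in $\cZ^r_\cE(a)$ where $\ker(a)$ maps to zero is open and closed, and is isomorphic to $\cZ^r_{\Eb}(\bar a)$. The restriction of $[\cZ^r_\cE(a)]$ to it is $\eu(\ker a)\cdot[\cZ^r_{\Eb}(\bar a)]$. See \cite[Definition 4.8]{FYZ2}.
\item[(Z2)] The fiber product of $\cZ^r_{\cE_1}(a_1)$ and $\cZ^r_{\cE_2}(a_2)$ over $\Sht^r_{\U(n)}$ is the disjoint union of the $\cZ^r_{\cE_1\oplus\cE_2}(a)$, for $a$ as in \eqref{kernel coefficients}. In its Chow group, $[\cZ^r_{\cE_1}(a_1)]\cdot[\cZ^r_{\cE_2}(a_2)]$ is the sum of their classes. See \cite[Theorem 7.1]{FYZ2}.
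\item[(Z3)] The classes $[\cZ^r_\cE(a)]$ are the virtual fundamental classes of the derived special cycles \cite[\S5 and Theorem 6.6]{FYZ2}. For $r>0$, the union of these over all $a$ is the derived stack over $\Sht^r_{\U(n)}$ classifying elements $v_i\in\RHom(\cE,\cF_i^\flat)$, together with identifications of the images of $v_i$ and $v_{i+1}$ in $\RHom(\cE,\cF_i)$ for $1\le i\le r$. Here $v_{r+1}={}^\tau v_1$.
\end{enumerate}


\subsection{Unbounded special cycles}
\label{ss:unbounded}


The canonical class is a square in $\Pic(X)$ \cite[XIII.12]{Wei}, so $\eta(\omega_X)=1$. This has two consequences. First,
\[
\co_X(D(a))\iso\Nm(\det\Eb)^{-1}\otimes\omega_X^{\rank(a)}
\]
shows that $\eta(D(a))=1$, so $\#\Diff(a)$ is even. Second, let $D$ be any effective divisor with $\eta(D)=1$. By class field theory $\omega_X(-D)$ is the norm of a line bundle $\cL_D$. This line bundle carries an injective hermitian morphism with divisor $D$.

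Any pair $(\cE,a)$ with $a$ injective can be enlarged inside its generic fiber to a \emph{maximal} pair, meaning one for which $a$ does not extend to a larger bundle. A maximal pair is self-dual at split places. At an inert place it has Gram matrix $\mathrm{diag}(1,\dots,1)$ or $\mathrm{diag}(1,\dots,1,\varpi)$, with $\varpi$ a uniformizer. This is because hermitian lattices are diagonalizable, and neither $\mathrm{diag}(\varpi,\varpi)$ nor $(\varpi^j)$ with $j\ge2$ is maximal. So for a maximal pair, $\mathrm{coker}(a)$ is the sum of the residue fields of the places above $\Diff(a)$.

Let $\kappa\supset k$ be algebraically closed, and let $v$ be an inert place of degree $d$. We label the points of $X'_\kappa$ above $v$ as $z_j$, for $j\in\Z/2d\Z$, in such a way that
\begin{equation}\label{points}
\tau z_j=z_{j+1},\qquad\sigma z_j=z_{j+d}.
\end{equation}

\begin{proposition}\label{prop:unbounded}
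If $\rank(a)\le n-3$, or if $\rank(a)=n-2$ and $\#\Diff(a)\le r$, then $\cZ^r_\cE(a)$ is not quasi-compact.
\end{proposition}

\begin{proof}
It is enough to construct $\bar k$-points at which $\cF_0$ has line subbundles of arbitrarily large degree. In doing so we may replace $(\cE,a)$ by any pair that receives a form-preserving morphism from it.

First replace it by $(\Eb,\bar a)$. If the rank is at most $n-3$, add orthogonally one copy of $\cL_{D(a)}$ and enough copies of $\cL_0$ to reach rank $n-2$. This makes $\Diff$ empty. We may therefore assume that $(\cE,a)$ is maximal of rank $n-2$, with $a$ injective and $\#\Diff(a)\le r$.

Let $\cG$ be the bundle between $\cE_{\bar k}$ and $\sigma^*\cE^\vee_{\bar k}$ for which $\cG/\cE_{\bar k}$ is supported exactly at the points $z_0,\dots,z_{d-1}$ above each $v\in\Diff(a)$. These include one point from each $\sigma$-orbit above $v$, so $\cG$ is self-dual. The bundle ${}^\tau\cG$ is described in the same way by $z_1,\dots,z_d$. It is thus obtained from $\cG$ by lowering at $z_0$ and raising at $\sigma z_0$, once for each $v$. This gives a unitary shtuka of rank $n-2$ with $\#\Diff(a)$ legs, all of whose bundles contain $\cE_{\bar k}$.

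Now add the hyperbolic plane $\cN\oplus\sigma^*\cN^\vee$, for any line bundle $\cN$ on $X'$. The number $r-\#\Diff(a)$ of missing legs is even. Insert them in pairs, by passing from $\cN$ to $\cN(-x)$ and back for some point $x$. We obtain a point of $\cZ^r_\cE(a)$ with $\cN_{\bar k}\subset\cF_0$.
\end{proof}

\begin{example}\label{ex:exist}
Let $n\ge3$, and let $D$ be a sum of an even number, greater than $r$, of distinct inert places. The orthogonal sum $\cE=\cL_D\oplus\cL_0^{\oplus(n-3)}$ falls under case (2) of Theorem \ref{thm:proper}. A maximal enlargement of $\cE\oplus\cL_D$ is self-dual of rank $n-1$. Adding it to a shtuka of rank one defines a morphism $\Sht^r_{\U(1)}\to\cZ^r_\cE(a)$. As $\Sht^r_{\U(1)}$ is nonempty and finite \'etale over $(X')^r$ \cite[Lemma 3.2.3]{CH}, the cycle surjects onto $(X')^r$.
\end{example}


\subsection{Properness in corank two}
\label{ss:proper}


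In this subsection $\rank(a)=n-2$ and $\#\Diff(a)>r$. Until Lemma \ref{lem:kernel} we also assume that $a$ is injective. Fix a nonzero rational differential $\omega_0$ on $X$, and use it to regard hermitian forms as function-valued. The divisor
\[
\Delta=D(a)+2\dv(\omega_0)
\]
has odd multiplicity at every place of $\Diff(a)$.

Consider a point of $\cZ^r_\cE(a)$ over a field $K$. The $\cF_i$ have a common generic fiber $V$, which is a vector space over $K(X')$ with a hermitian form $h$, linear in the first variable. The isometry ${}^\tau\cF_0\iso\cF_r$ gives a $\tau$-linear map $\varphi\colon V\to V$. It satisfies $h(\varphi x,\varphi y)=\tau h(x,y)$, its image spans $V$, and it fixes the generic fiber $\cE_{F'}$ of $\cE$ pointwise. Hence it preserves the orthogonal complement $W$ of $\cE_{F'}$, which has dimension $2$.

Put $\cG=\cF_0\cap W$ and $Y=\sum_i\sigma x_i$. From $\cF_r\subset\cF_0(Y)$ we see that
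\begin{equation}\label{R1}
\varphi\ \text{ extends to a morphism }\ {}^\tau\cG\to\cG(Y).
\end{equation}

Choose a basis $\epsilon$ of $\bigwedge^2W$. Let $\mu$ be its Gram determinant, and write $\varphi(\epsilon)=u\epsilon$, so that $u\sigma(u)\mu=\tau(\mu)$. Define a $\sigma$-linear map $J\colon W\to W$ by
\[
x\wedge Jy=h(x,y)\,\epsilon .
\]
A line in $W$ is $J$-stable if and only if it is isotropic. We have
\begin{equation}\label{R2}
J^2=-\mu,\qquad\varphi J=uJ\varphi .
\end{equation}
For the first relation, write $\epsilon=e_1\wedge e_2$ with $e_1\perp e_2$. Then $Je_1=h(e_1,e_1)e_2$ and $Je_2=-h(e_2,e_2)e_1$. For the second, apply $\varphi$ to the equation defining $J$.

Let $B$ be the divisor of $\epsilon$ as a rational section of $\det\cF_0\otimes\det\cE^{-1}$. The bundle $\cF_0$ is self-dual, $\det(a)$ has divisor $\nu^*D(a)$, and $\det\cF_r=(\det\cF_0)(Y-\sigma Y)$. Therefore
\begin{equation}\label{R3}
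\dv(\mu)=B+\sigma B-\nu^*\Delta,\qquad\dv(u)=\tau B-B+\sigma Y-Y .
\end{equation}

The next lemma uses only these three relations. It does not require $\varphi$ to be injective, so it will also apply to degenerations.

\begin{lemma}\label{lem:parity}
Let $\kappa\supset k$ be algebraically closed. Suppose given on $X'_\kappa$ a vector bundle $\cG$ with generic fiber $W$, a $\tau$-linear map $\varphi$ and a $\sigma$-linear map $J$ on $W$, nonzero rational functions $\mu$ and $u$, a divisor $B$, and an effective divisor $Y$ of degree $r$. If \eqref{R1}, \eqref{R2}, and \eqref{R3} hold, then there is no line $W'\subset W$ with $JW'\subset W'$ and $0\ne\varphi(W')\subset W'$.
\end{lemma}

\begin{proof}
Suppose $e$ spans such a line. Write $Je=\lambda e$ and $\varphi e=ge$, so that $g\ne0$. By \eqref{R2} we have $\lambda\sigma(\lambda)=-\mu$ and $g/\sigma(g)=u\lambda/\tau(\lambda)$. With $B'=B-\dv(\lambda)$, the relations \eqref{R3} become
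\begin{equation}\label{normalized}
B'+\sigma B'=\nu^*\Delta,\qquad(1-\sigma)\big(\dv(g)+Y\big)=\tau B'-B'.
\end{equation}
Let $C$ be the divisor of $e$ as a rational section of the line bundle $\cN=\cG\cap W'$. By \eqref{R1}, $\varphi$ induces a nonzero morphism ${}^\tau\cN\to\cN(Y)$. Its divisor of zeros
\[
Z=\dv(g)+Y+C-\tau C
\]
is effective of degree $r$.

Fix $v\in\Diff(a)$, and label the points above it as in \eqref{points}. Write $\deg_v$ for the sum of the multiplicities of a divisor at all $2d$ of these points. Summing the second relation of \eqref{normalized} over $z_1,\dots,z_d$, and then using the first, gives
\[
\deg_v(\dv(g)+Y)\equiv B'(z_0)-B'(z_d)\equiv\Delta(v)\equiv1\pmod2 .
\]
Since $\deg_v(C-\tau C)=0$, the integer $\deg_v(Z)$ is odd. So $Z$ contains a point above every $v\in\Diff(a)$. This contradicts $\#\Diff(a)>r$.
\end{proof}

\begin{lemma}\label{lem:bounded}
The stack $\cZ^r_\cE(a)$ is quasi-compact.
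\end{lemma}

\begin{proof}
Consider a geometric point. We have $\deg\cF_0=n\deg(\omega_X)$. The bundle $\cG$ is the kernel of $\cF_0\iso\sigma^*\cF_0^\vee\to\sigma^*\cE^\vee$. The image of this map contains $\cE$, so $\deg\cG\le\deg\cF_0-\deg\cE$.

Let $\cN\subset\cF_0$ be a line subbundle. Suppose its degree exceeds a suitable constant, which depends only on $\cE$, $X$, and $r$. Then $\cN\to\sigma^*\cE^\vee$ vanishes, so $\cN\subset\cG$. For degree reasons, the morphisms $\cN\to\sigma^*\cN^\vee$ and ${}^\tau\cN\to(\cG/\cN)(Y)$ also vanish. The generic fiber of $\cN$ is then an isotropic $\varphi$-stable line in $W$, contrary to Lemma \ref{lem:parity}.

Thus the degrees of the line subbundles of $\cF_0$ are uniformly bounded above, and $\cF_0$ ranges over a bounded family. The morphism from $\cZ^r_\cE(a)$ to the stack of vector bundles on $X'$ given by $\cF_0$ is of finite type, so the lemma follows.
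\end{proof}

\begin{proposition}\label{prop:valuative}
The stack $\cZ^r_\cE(a)$ is proper.
\end{proposition}

\begin{proof}
The stack is separated and of finite type. Let $R$ be a complete discrete valuation ring over $k$, with uniformizer $\varpi$, fraction field $K$, and algebraically closed residue field $\kappa$. We must extend a given $K$-point to $R$, and may replace $K$ by finite extensions along the way. The legs extend because $X'$ is proper.

Let $A$ be the local ring of $X'_R$ at the generic point of the special fiber. It is a discrete valuation ring containing $F'$, with uniformizer $\varpi$ and residue field $\kappa(X')$. Its valuation is preserved by $\sigma$ and multiplied by $q$ under $\tau$. As $X'_R$ is a regular surface, a vector bundle on $X'_R$ is the same as a vector bundle on $X'_K$ together with an $A$-lattice in its generic fiber. A morphism extends exactly when it respects the lattices.

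\emph{Step 1: a stable lattice.} After extending $K$, rescale $\epsilon$ by an element of $K$ so that $\mu\in A^\times$. Then $u\in A^\times$, because $u\sigma(u)\mu=\tau(\mu)$.

There is an $e\in W$ such that $e$ and $\varphi e$ are independent. Indeed, suppose every line is $\varphi$-stable, and take a basis with $\varphi e_i=g_ie_i$. The vectors $e_1+\lambda e_2$ then give $g_1\lambda=g_2\tau(\lambda)$ for all $\lambda\in K$, which is impossible.

Write $\varphi^2e=\alpha\,\varphi e+\beta e$, where necessarily $\beta\ne0$. Replacing $e$ by $\lambda e$ with $\lambda\in K^\times$ multiplies $\alpha$ by $\lambda^{q^2-q}$ and $\beta$ by $\lambda^{q^2-1}$. After extending $K$ we may thus assume that $\alpha,\beta\in A$, and that one of them is a unit. The lattice $M_0=Ae+A\varphi e$ is then $\varphi$-stable. On the two-dimensional space $M_0/\varpi M_0$ we have $\varphi^2\neq0$, so $\varphi$ is not nilpotent there.

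By \eqref{R2}, the lattice $M=M_0+JM_0$ is stable under both $\varphi$ and $J$. The map $\varphi$ is not nilpotent on $M/\varpi M$ either, since otherwise $\varphi^iM\subset\varpi M_0$ for large $i$.

\emph{Step 2: the lattice does not degenerate.} Use $M$ to extend $\cG$ to $X'_R$. Then \eqref{R1} holds on $X'_R$. So does \eqref{R3}, with each divisor replaced by its closure, because $\mu$ and $u$ are units of $A$. Restricting to the special fiber gives data as in Lemma \ref{lem:parity}, with generic fiber $M/\varpi M$.

Suppose $\varphi$ is not bijective on $M/\varpi M$. Its image is then a line. This line is $J$-stable by \eqref{R2}, and $\varphi$ does not kill it by Step 1. That contradicts Lemma \ref{lem:parity}. Hence $\varphi(M)$ generates $M$.

\emph{Step 3: extending the shtuka.} Write $\bigwedge^2M=\varpi^iA\epsilon$. Step 2 gives $qi=i$, so $i=0$. As $JM\subset M$, the definition of $J$ shows that $h$ is $A$-valued on $M$. Its Gram determinant is a unit, so $M$ is self-dual. Therefore
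\[
\Lambda=(A\otimes_{F'}\cE_{F'})\oplus M\subset V
\]
is a self-dual lattice generated by $\varphi(\Lambda)$.

Use $\Lambda$ to extend every $\cF_i$ and $\cF^\flat_i$ to $X'_R$. The hermitian isomorphisms, the isometry $\cF_r\iso{}^\tau\cF_0$, the morphisms from $\cE$, and the inclusions of $\cF_i^\flat$ all extend. The determinant of $\cF^\flat_i\to\cF_{i-1}$ has divisor exactly the graph of $x_i$, so the cokernel is a sheaf on that graph. The cokernel is $R$-flat, because the map is injective on the special fiber. It is therefore a line bundle on the graph. The same argument applies to $\cF_i^\flat\to\cF_i$, and we have constructed an $R$-point of $\cZ^r_\cE(a)$.
\end{proof}

We now drop the assumption that $a$ is injective.

\begin{lemma}\label{lem:kernel}
In both cases of Theorem \ref{thm:proper} we have $\cZ^r_\cE(a)\iso\cZ^r_{\Eb}(\bar a)$, and
\[
[\cZ^r_\cE(a)]=\eu(\ker a)\cdot[\cZ^r_{\Eb}(\bar a)].
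\]
\end{lemma}

\begin{proof}
By (Z1), it suffices to show that $\ker(a)$ maps to zero at every geometric point. Choose a subsheaf $\cE'\subset\cE$ that is generically a complement to $\ker(a)$. The restriction $a'$ of $a$ to $\cE'$ is injective, and $\Diff(a')=\Diff(a)$.

The image of a rational section of $\ker(a)$ is an isotropic $\varphi$-fixed vector in the orthogonal complement $W$ of $\cE'$. In case (1), $W$ is nondegenerate of dimension at most $1$, so the vector is zero. In case (2) it is zero by Lemma \ref{lem:parity}, applied to $(\cE',a')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:proper}]
Properness in case (1) is known, as recalled in the introduction. In case (2) it follows from Proposition \ref{prop:valuative} and Lemma \ref{lem:kernel}. Proposition \ref{prop:unbounded} treats all remaining cases.
\end{proof}


\subsection{A summation formula}
\label{ss:poisson}


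The following identity is an instance of the modularity theorem \cite{FYZ3}. It has a short direct proof.

\begin{proposition}\label{prop:poisson}
Let $\mathcal U\subset\Sht^r_{\U(n)}$ be a quasi-compact open substack. Let $\cK$ be a vector bundle on $X'$ of rank at most $n$, and put $\cE_1=\sigma^*\cK^*$. Assume that $\Ext^1(\cE_1,-)$ vanishes on all the $\cF_i$ and $\cF^\flat_i$ at every geometric point of $\mathcal U$. Then, in the Chow group of $\mathcal U$,
\[
\sum_{a_1}[\cZ^r_{\cE_1}(a_1)]=q^{n\deg\cK}\,\eu(\cK).
\]
\end{proposition}

\begin{proof}
The spaces $\Hom(\cE_1,\cF_i^\flat)$ and $\Hom(\cE_1,\cF_i)$ form vector bundles $V_i$ and $W_i$ on $\mathcal U$. A self-dual bundle has Euler characteristic $0$, so $W_i$ has rank $N=n\deg\cK$. If $r=0$ the claim is simply that $\Hom(\cE_1,\cF_0)$ has $q^N$ elements. Assume $r>0$.

There are inclusions of subbundles $\alpha_i\colon V_i\to W_{i-1}$ and $\beta_i\colon V_i\to W_i$, with
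\[
\mathrm{coker}(\alpha_i)\iso x_i^*\cE_1^*\otimes\ell_i^{-1} .
\]
Moreover $W_r\iso\mathrm{Frob}^*W_0$. By (Z3), the union of the derived special cycles is the derived zero locus, in the total space of $V=\bigoplus_iV_i$, of the section
\[
\big(\beta_1v_1-\alpha_2v_2,\ \dots,\ \beta_{r-1}v_{r-1}-\alpha_rv_r,\ \beta_rv_r-{}^\tau(\alpha_1v_1)\big)
\]
of $\bigoplus_{i=1}^rW_i$. Its virtual class is the localized top Chern class of this section.

Let $\mathbb P\to\mathcal U$ be the bundle of lines in $V\oplus\co$, with homogeneous coordinates $(v:z)$. The first $r-1$ components extend to sections of $W_i(1)$ on $\mathbb P$. The last extends to the section
\[
z^{q-1}\beta_rv_r-{}^\tau(\alpha_1v_1)\quad\text{of}\quad W_r(q)=\mathrm{Frob}^*(W_0(1)).
\]
These sections have no common zero with $z=0$. Indeed, the last equation would give $v_1=0$, and the others would then give $v_2=\dots=v_r=0$.

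Frobenius pullback multiplies $c_N$ by $q^N$. So the pushforward of the virtual class to $\mathbb P$ is
\[
q^N\prod_{i=0}^{r-1}c_N(W_i(1))=q^N\,c_{\mathrm{top}}(V(1))\prod_{i=1}^rc_{\mathrm{top}}\big(\mathrm{coker}(\alpha_i)(1)\big).
\]
Now $c_{\mathrm{top}}(V(1))$ is the class of the section $v=0$, along which $\co(1)$ is trivial. The pushforward to $\mathcal U$ is therefore $q^N\prod_ic_{\mathrm{top}}(x_i^*\cE_1^*\otimes\ell_i^{-1})$. These $r$ bundles are the duals of those defining $\eu(\cK)$. The resulting signs cancel because $r$ is even.
\end{proof}


\subsection{Degrees of proper special $0$-cycles}
\label{ss:ASW}


\begin{proof}[Proof of Theorem \ref{thm:ASW}]
For a pair $(\cE,a)$ of rank $n$ with $\cZ^r_\cE(a)$ proper, put
\[
\Err(\cE,a)=\deg\,[\cZ^r_\cE(a)]-\partial^r\bE(\cE,a;s).
\]
Let $c$ be the rank of $\cK=\ker(a)$. Theorem \ref{thm:proper} gives $c\le2$. We show $\Err(\cE,a)=0$ by induction on $c$. The case $c=0$ is the main theorem of \cite{FYZ1}, in the form given in \cite[Theorem 3.1.1]{CH}. Let $c\in\{1,2\}$.

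\emph{Step 1: the shape of the error.} By Lemma \ref{lem:kernel} and Proposition \ref{prop:degenerate}, the error depends only on $\cK$ and $(\Eb,\bar a)$. Denote it by $\Err(\cK,\Eb,\bar a)$. By Theorem \ref{thm:proper}, this is defined for every vector bundle $\cK$ of rank $c$.

Let $\cL$ be a line bundle of degree $1$ on $X'$, which exists because $k$ is finite. The class $\eu(\cK\otimes\cL^t)$ is a polynomial in $t$. On the analytic side, take the coefficient of $s^r$ in the Laurent expansion of \eqref{homogeneity} for $\cL^t$. For $j=0$ and $j=c$ the multiplier is $q^{\mp cst}$, which yields a polynomial in $t$. The only other possibility is $(c,j)=(2,1)$, where the multiplier is $q^{-t}$. Hence
\begin{equation}\label{shape}
\Err(\cK\otimes\cL^t,\Eb,\bar a)=P(t)+C\,q^{-t}\qquad\text{for all }t\in\Z,
\end{equation}
where $P$ is a polynomial and $C$ is a constant. If $c=1$ then $C=0$.

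\emph{Step 2: the recursion.} Put $\cK_t=\cK\otimes\cL^t$ and $\cE_t'=\sigma^*\cK_t^*$. Choose a quasi-compact open $\mathcal U$ containing the image of the proper stack $\cZ^r_{\Eb}(\bar a)$. For $t\gg0$, both Proposition \ref{prop:poisson} and Lemma \ref{lem:analytic recursion} apply to $\cK_t$, the latter with $(\cE_2,a_2)=(\Eb,\bar a)$.

Intersect the identity of Proposition \ref{prop:poisson} with $[\cZ^r_{\Eb}(\bar a)]$, use (Z2), and take degrees. Then subtract $\partial^r$ of the identity of Lemma \ref{lem:analytic recursion}. The result is
\begin{equation}\label{recursion}
q^{n\deg\cK_t}\,\Err(\cK_t,\Eb,\bar a)=\sum_{b=\left(\begin{smallmatrix}*&*\\ *&\bar a\end{smallmatrix}\right)}\Err(\cE_t'\oplus\Eb,b).
\end{equation}
All cycles on the right are finite over $\cZ^r_{\Eb}(\bar a)$, hence proper. Each $\ker(b)$ has rank at most $c$. By induction, only those $b$ for which it has rank exactly $c$ contribute.

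\emph{Step 3: the estimate.} Such a $b$ has the same rank as $\bar a$, so it is determined by its off-diagonal block $\beta\colon\cE_t'\to\sigma^*\Eb^\vee$. By Riemann-Roch there are $O(q^{c(n-c)t})$ choices of $\beta$. The kernel of $b$ equals the kernel of
\[
(\beta,\bar a)\colon\cE_t'\oplus\Eb\to\sigma^*\Eb^\vee ,
\]
because both are subbundles of rank $c$ and one contains the other. This has two consequences.

First, the quotient by $\ker(b)$ lies between $\Eb$ and $\sigma^*\Eb^\vee$, and its hermitian form extends $\bar a$. It therefore belongs to a finite set of pairs independent of $t$.

Second, $\ker(b)$ projects injectively to $\cE_t'$, with cokernel embedding in $\mathrm{coker}(\bar a)$. So $\ker(b)\iso\cK'\otimes(\sigma^*\cL)^{-t}$ for a subsheaf $\cK'\subset\sigma^*\cK^*$ of bounded colength. There are finitely many such $\cK'$.

Apply \eqref{shape} to these finitely many data, with $\sigma^*\cL$ and $-t$ in place of $\cL$ and $t$. It shows that the terms on the right of \eqref{recursion} are uniformly $O(t^Mq^{(c-1)t})$, for some $M$. As $\deg\cK_t=\deg\cK+ct$, we conclude that
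\[
P(t)+C\,q^{-t}=O\big(t^Mq^{-(c^2-c+1)t}\big)\qquad(t\to+\infty).
\]
This forces $P=0$. If $c=2$ the right hand side is $O(t^Mq^{-3t})$, which also forces $C=0$. Taking $t=0$ in \eqref{shape} completes the induction.
\end{proof}


\subsection{Proofs of the intersection formulas}
\label{ss:main}


Write $n=m_1+m_2$, and fix any pair $(\cE_2,a_2)$ of rank $m_2$. With $\widetilde D$ as in \S\ref{ss:eisenstein}, define a function on $[H_{m_1}]/K_{m_1}$ by
\[
\mathscr D(g_1)=\frac{q^{\frac n2d(\cE_2)}}{\chi(\det\cE_2)}\,\partial^r\widetilde D(g_1,s).
\]
The following extends \cite[Theorem 1.2.2]{CH} to all proper special cycles. The deduction follows \cite[\S3.3]{CH}.

\begin{theorem}\label{thm:kernel}
Let $(\cE_1,a_1)$ have rank $m_1$. If at least one of $\cZ^r_{\cE_1}(a_1)$ and $\cZ^r_{\cE_2}(a_2)$ is proper, then
\[
\deg\big(Z^{r,\chi}_{(\cE_1,a_1)}\cdot[\cZ^r_{\cE_2}(a_2)]\big)=\mathscr D_{(\cE_1,a_1)} .
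\]
\end{theorem}

\begin{proof}
The fiber product of the two cycles is finite over each of them, hence proper. Theorem \ref{thm:ASW} therefore applies to every piece of the decomposition (Z2). Sum over the pieces and use \eqref{kernel coefficients}, noting that $d(\cE)$ is additive and $\chi(\det\cE)$ is multiplicative in direct sums.
\end{proof}

Taking the $(\cE_2,a_2)$-coefficient in Proposition \ref{prop:duplication} and applying $\partial^r$ gives
\begin{equation}\label{pairing}
\int_{[H_{m_1}]}f\,\mathscr D=\frac{q^{\frac n2d(\cE_2)}}{\chi(\det\cE_2)}\,\partial^r\widetilde E^{\mathrm{Kl}}_{(\cE_2,a_2)}(s,f).
\end{equation}
The integral is a finite sum, so it commutes with differentiation.

\begin{proof}[Proof of Theorems \ref{thm:GKZ} and \ref{thm:all ranks}]
Suppose $\cZ^r_{\cE_2}(a_2)$ is proper. Theorem \ref{thm:kernel} then applies to every $(\cE_1,a_1)$, and shows that
\[
\deg\big(Z^{r,\chi}(g_1)\cdot[\cZ^r_{\cE_2}(a_2)]\big)=\mathscr D(g_1)
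\]
for all $g_1\in H_{m_1}(\A_F)$. Integrating against $f$ and using \eqref{pairing} proves Theorem \ref{thm:all ranks}. When $m_1=m_2$, substituting \eqref{square} into \eqref{klingen} and \eqref{main} gives Theorem \ref{thm:GKZ}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:no properness}]
Choose a nonempty finite set of places $S\supset\Diff(a_0)$, and let $\Omega$ consist of the isometry classes of $a_0$ at these places. If $(\cE,a)$ has type $\Omega$, then $a$ is injective and $\Diff(a)\supset\Diff(a_0)$. Its special cycle is therefore proper, by Theorem \ref{thm:proper}. With the pairs and constants of Proposition \ref{prop:poincare}(1), define
\[
\vartheta_c=\sum_jc_j\,Z^{r,\chi}_{(\cE^{(j)},a^{(j)})}\in\Ch_c^{rm_1}(\Sht^r_{\U(n)})_\C .
\]
Apply that proposition to the composition of $Z^{r,\chi}$ with an arbitrary linear form. This shows that $\vartheta_c$ maps to $\vartheta^{r,\chi}(f)$. For any $(\cE_2,a_2)$, Theorem \ref{thm:kernel} gives
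\[
\deg\big(\vartheta_c\cdot[\cZ^r_{\cE_2}(a_2)]\big)=\sum_jc_j\,\mathscr D_{(\cE^{(j)},a^{(j)})}=\int_{[H_{m_1}]}f\,\mathscr D ,
\]
and \eqref{main} follows from \eqref{pairing}.

It remains to check the two sufficient conditions. If $n=2$, the cusp form $f$ has a nonzero coefficient with $a_0\ne0$, and the corresponding cycle is proper. For the other condition, let $S$ consist of more than $r$ inert places at which $\pi_v$ is an irreducible principal series. Let $\Omega_v$ be the class of matrices whose determinant has odd order at $v$. By Proposition \ref{prop:poincare}(2), $f$ has a nonzero coefficient of type $\Omega$. Its index satisfies $\Diff(a_0)\supset S$ and $\rank(a_0)=m_1\ge n-2$, so its special cycle is proper by Theorem \ref{thm:proper}.
\end{proof}


\end{document}
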